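\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\begin{document}

\title{Stable hypersurfaces with nonzero constant mean curvature in space forms of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for all large $n$, there is a complete, noncompact, stable hypersurface immersed in $\R^{n+1}$ with constant mean curvature $H\neq0$ and bounded second fundamental form. This answers do Carmo's question in the negative. In particular, in high dimension the growth hypotheses of the known nonexistence theorems cannot be removed. Such hypersurfaces also exist in $\mathbb S^{n+1}$ and $\mathbb H^{n+1}$, for every sufficiently large $H$.

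\noindent{\it M.S.C. 2020.} 53A10, 53C42, 49Q20.
\end{abstract}

\section{Introduction}

Do Carmo asked whether a complete, noncompact, stable hypersurface with constant mean curvature in $\R^{n+1}$ has to be minimal \cite[p.~133]{Do}. S. Ilias, B. Nelli and M. Soret deduced from their Caccioppoli's inequalities that this is so when $n\le5$ and a suitable $L^p$ norm of the traceless second fundamental form grows at most polynomially \cite[Theorem 4.1, Corollary 6.3]{INS}. One would like to remove both restrictions. We show that this is impossible.

Throughout, hypersurfaces are two-sided. In a space of constant curvature $c$, we call $M^n$ \emph{stable} if $\int_M|\nabla f|^2\ge\int_M(|A|^2+nc)f^2$ for all $f\in C_0^\infty(M)$. No volume constraint is imposed, so a stable hypersurface is also weakly stable and has index zero.

\medskip

{\bf Theorem} (see Theorem \ref{main}). {\it There is $n_0$ such that, for every $n\ge n_0$ and every $H>0$, the space $\R^{n+1}$ contains a complete, connected, noncompact, stable immersed hypersurface with constant mean curvature $H$ and bounded second fundamental form. The same holds in $\mathbb S^{n+1}$ and $\mathbb H^{n+1}$ for every $H\ge H_0(n)$.}

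\medskip

Let us recall what was known. The answer to do Carmo's question is positive for $n=2$ \cite{LR,S}, for $n=3,4$ \cite{Ch,ENR} and for $n=5$ \cite{CHL,Mi}. Z. Wang \cite{W} reached $n=6$, using the stable Bernstein theorem of \cite{HLW}. In arbitrary dimension, the answer is positive under subexponential volume growth \cite{INS2,NP}, and G. Niu \cite{N} proved that it is positive for properly embedded hypersurfaces.

In hyperbolic space, stable examples with $H>1$ were known. These are the tubes of \cite{W}, and the hypersurfaces of F. Gaia, R. Mazzeo and I. Miranda \cite{GMM}, which are invariant under Schottky groups. In each fixed dimension their mean curvature is bounded. It is asked in \cite{GMM} for the least threshold above which no example exists. For $n\ge n_0$ there is no such threshold.

Our hypersurface is modelled on a tree of cylinders $\R^k\times\mathbb S^m$, with $k$ a small fixed fraction of $m$. Over a ball of fixed radius in $\R^k$, the unit cylinder is very stable: its first Dirichlet eigenvalue is of order $k^2$, while $|A|^2=m$. A large first eigenvalue of the base is also what stabilizes the tubes of \cite{W}. We hold such a piece open by crossing it, near its boundary, with exponentially many copies of the previous stage of the construction. The copies point in random, almost orthogonal directions.

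The difficulty is that an error in the radius is amplified towards the center of each cylinder. We prevent the errors from accumulating by choosing the density of the copies from their actual shape. This works because each copy moves by only $O(m^{-1}\log m)$ when it is attached, whatever its own error. Unlike the gluing constructions of \cite{BK}, ours has no small necks, and the small parameter is $1/n$. We borrow three classical devices: random coverings of small multiplicity \cite{ER}, the coupling of a gradient with a height function \cite{K}, and the subtraction of a constant from the angle function \cite{EH}.

The article is organized as follows. Section \ref{barriers} contains the barriers, and Section \ref{trees} describes the flat manifolds in which we work. In Section \ref{estimates} we prove the a priori estimates. In Section \ref{random} we choose the positions of the copies, and in Section \ref{gluing} we glue them. The Theorem and its consequences are in Section \ref{applications}.

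\section{Stability notions and barriers}\label{barriers}

Until Section \ref{applications}, all ambient manifolds are flat, and $\bar\nabla,\bar\Delta$ denote ambient derivatives. Let $\Omega$ be a compact domain with boundary $\Sigma$ and outer normal $\nu$. We put $A=\bar\nabla\nu$ and $h={\rm tr}A=nH$.

Given a smooth function $\cH$, the critical points of
$$\mathcal F(\Omega)={\rm Per}(\Omega)-\int_\Omega\cH$$
satisfy $h=\cH$. Their \emph{stability operator} is $L=\Delta+|A|^2+\partial_\nu\cH$. A normal variation with speed $f$ changes $h-\cH$ at the rate $-Lf$. We call $\Omega$ stable if $-L\ge0$, and strictly stable if the first eigenvalue of $-L$ is positive.

If $L\phi\le-\mu\phi$ for some $\phi>0$ and $\mu>0$, then $-L\ge\mu$ and $L$ satisfies the maximum principle \cite{FCS}. Moving a strictly stable domain slightly along the first eigenfunction gives $h<\cH$ if we move inwards, and $h>\cH$ if we move outwards.

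\begin{lemma}\label{min}
Let $E^-\subset{\rm int}\,E^+$ be compact sets. Assume that, near each $X\in\partial E^-$, the set $E^-$ contains a smooth domain with $X$ on its boundary and $h<\cH$ at $X$. Assume that, near each $X\in\partial E^+$, the set $E^+$ is contained in a smooth domain with $X$ on its boundary and $h>\cH$ at $X$. Then $\mathcal F$ has a minimizer $\Omega$ among the sets between $E^-$ and $E^+$, and $E^-\subset{\rm int}\,\Omega\subset\Omega\subset{\rm int}\,E^+$. Outside a closed set of dimension at most $n-7$, the boundary of $\Omega$ is smooth and stable, with $h=\cH$.
\end{lemma}

\begin{proof}
A minimizer exists by compactness. At $X\in\partial E^+$, bend the smooth domain so that its boundary touches $E^+$ only at $X$. Its signed distance $\rho$ satisfies $\bar\Delta\rho>\cH$ near $X$. By the divergence theorem, removing $\Omega\cap\{\rho>-t\}$, for small $t>0$, lowers $\mathcal F$ unless this set is null. So $\Omega$ stays away from $X$. The argument at $\partial E^-$ is symmetric. Hence $\Omega$ is a local minimizer without constraints, and the regularity is standard \cite[Part III]{Ma}.
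\end{proof}

We fix a small $\eps>0$, then a large integer $K$, and then take $n$ large. We set
$$k=\lfloor n/K\rfloor,\qquad m=n-k,\qquad b=4K,$$
$$\gamma_0=\frac{12\log m}{m},\qquad \eta=\frac{\log^2m}{m},\qquad \theta=m^{-3/4},\qquad \theta_1=(e^{9b}+2)\theta .$$
Thus $\gamma_0\ll\eta\ll\theta$. \emph{Absolute} constants depend on none of $\eps,K,n$. The constants $C$ and the symbols $O,o$ may depend on $\eps$ and $K$, but never on $n$ or on the stage of the construction. Derivatives are measured in operator norm.

For a unit vector $v$, define
$$\cD_vZ=\bar\Delta Z-\bar\nabla^2Z(v,v)-m\,\partial_vZ .$$
On a hypersurface one has
\begin{equation}\label{restr}
\Delta Z=\cD_\nu Z+(m-h)\partial_\nu Z .
\end{equation}
The inequalities below hold for \emph{every} $v$, so they can be added. For $\gamma_0\le\vartheta\le\theta$, let $F_\vartheta(s)$ be a smooth nondecreasing function, equal to $e^s$ for $s\ge-m\vartheta/2$ and to $0$ for $s\le-m\vartheta/2-1$. We take its first two derivatives to be $O(e^{-m\vartheta/2})$ in between.

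Write $X=(x,z)\in\R^k\times\R^{m+1}$, and let $d$ be the distance to the disc $\{|x|\le20,\ z=0\}$. Away from the disc, $d$ is $C^{1,1}$ and piecewise smooth. Differential inequalities that involve it hold on each piece, hence weakly.

\begin{lemma}\label{tube}
Let $w=w(x)$ satisfy $\|w\|_{C^2}=O(\vartheta)$. Put $s=\frac m2(1+w-d)$ and $q=\partial_v(d-w)$. On $\{1/2\le d\le1.2\}$,
\begin{equation}\label{t1}
e^{-s}\cD_ve^s\le\frac{m^2}2(d-1)+\frac m2\bar\Delta w-\frac{m^2}4(1-q)^2+o(m^2\vartheta).
\end{equation}
Where $w\ge\vartheta$ and $w$ is a constant multiple of $e^{-b|x|^2}$, one has $\bar\Delta w\le-7mw$ and
\begin{equation}\label{t2}
\cD_vF_\vartheta(s)\le-\Big(2m^2\vartheta+\frac{m^2}4(1-q)^2\Big)F_\vartheta(s)+Cm^2e^{-m\vartheta/2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\bar\nabla^2s(v,v)=O(m)$, a direct computation gives
$$e^{-s}\cD_ve^s=\frac{m^2}4\big(1+|\bar\nabla(d-w)|^2-(1-q)^2\big)+\frac m2\bar\Delta(w-d)+O(m).$$
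We have
$$\bar\Delta d\ge\frac md+\frac{k-1}{22}|\bar\nabla_xd|,\qquad |\bar\nabla(d-w)|^2\le1+O(\vartheta)|\bar\nabla_xd|+O(\vartheta^2).$$
The terms containing $|\bar\nabla_xd|$ therefore have a nonpositive sum. With $1-1/d\le d-1$, this proves \eqref{t1}.

Next, $bk\ge4m$ gives $\bar\Delta w=(4b^2|x|^2-2bk)w\le-7mw$. If $s\ge-m\vartheta/2$, then $d-1\le2w$, and \eqref{t2} follows from \eqref{t1}. Otherwise every term of \eqref{t2} is $O(m^2e^{-m\vartheta/2})$.
\end{proof}

The next lemma plays the same role for an arbitrary domain. It requires no curvature bound.

\begin{lemma}\label{depth}
Let $\delta$ be the distance to the complement of a smooth compact domain $G$, and let $Z=F_{\gamma_0}\big(\frac m2(\delta-\gamma_0)-2\big)$. Consider an open set such that, for its points in $G$, the nearest points of $\partial G$ have $h\ge m+1$. On this set, for every constant unit vector $v$,
$$\cD_vZ\le-\frac m2Z+Cm^{-4}$$
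in the sense of distributions.
\end{lemma}

\begin{proof}
The function $Z$ vanishes for $\delta\le2/m$, and $\delta$ is locally semiconcave in ${\rm int}\,G$. So it suffices to compute off the cut locus. There the eigenvalues of $-\bar\nabla^2\delta$ on $\bar\nabla\delta^\perp$ are $\kappa_i/(1-\kappa_i\delta)$, where $\kappa_i<1/\delta$ are the principal curvatures at the nearest point. Let $y_i$ be the squared components of $v$ in the principal directions, and let $q=-\partial_v\delta$. Minimizing over $\kappa_i$ gives
$$\frac{\kappa_i(1-y_i)}{1-\kappa_i\delta}\ge\kappa_i-\frac{(1-\sqrt{1-y_i})^2}{\delta}.$$
The function $(1-\sqrt{1-y})^2$ is convex and vanishes at $0$, and $\sum y_i=1-q^2$. Hence
$$\bar\Delta\delta-\bar\nabla^2\delta(v,v)\le-h+(1-q)^2/\delta .$$
For $\delta\ge4/m$ this yields
$$\cD_vZ\le\frac m2Z\Big(m-h-(1-q)^2\Big(\frac m2-\frac1\delta\Big)\Big)\le-\frac m2Z.$$
For $2/m\le\delta\le4/m$ it yields $\cD_vZ\le Cm^2e^{-m\gamma_0/2}=Cm^{-4}$, while $Z\le m^{-6}$.
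\end{proof}

\section{Trees of tubes}\label{trees}

A \emph{placement} is a rigid motion $a(X)=p_a+Q_aX$ such that
$$p_a\in\R^k\times\{0\},\qquad 15\le|p_a|\le20-\eps,\qquad Q_a(\R^k\times\{0\})\subset\{0\}\times\R^{m+1}.$$
Let $P_a$ be the orthogonal projection onto $Q_a(\R^k\times\{0\})$. Put $(x_a,z_a)=a^{-1}(X)$ and $d_a=|z_a|$. Then
\begin{equation}\label{da}
|x_a|=|P_az|,\qquad d_a^2=|x-p_a|^2+|z|^2-|P_az|^2 .
\end{equation}
For a finite set $S$ of placements, let $N(X)=\#\{a\in S: d_a(X)\le1+\theta_1\}$. We call $S$ \emph{admissible} if:

\begin{itemize}
\item[(S1)] $\#S\le e^{\eps m/2}$, and $\|P_aP_{a'}\|\le1/10$ for $a\ne a'$;
\item[(S2)] $N(X)\le m^2$ whenever $d(X)\ge1+4\theta_1$;
\item[(S3)] $N(X)\le e^{30m\theta_1}$, unless $X\in\{|x|<18,\ d<1-\eta\}$ or $d_a(X)<1-\eta$ for some $a\in S$.
\end{itemize}

By (S1), $|P_az|^2+|P_{a'}z|^2\le1.1|z|^2$. Hence the sets $\{d_a<1.2\}$ are pairwise disjoint in the region $|z|\ge1.8$.

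A \emph{tree of depth $0$}, or \emph{leaf}, is the flat manifold $(\R^k/50\mathbb Z^k)\times\{|z|<1.2\}$. On it we set $d=|z|$, and Lemma \ref{tube} remains valid.

A \emph{tree of depth $\ell+1$} is built from a tree of depth $\ell$ and an admissible set $S$. Take the \emph{root tube} $U=\{d<1.2\}\subset\R^{n+1}$ and, for each $a\in S$, a copy $\cU_a$ of the given tree. Map the part $\{|x|<3\}$ of the root tube of $\cU_a$ into $\R^{n+1}$ by $a$. Identify those points of these parts and of $U$ that have the same image, and no others. No identification takes place where $|x_a|\ge1.8$, so the result $\cU$ is a flat manifold containing each $\cU_a$.

Thus $\cU$ is a union of tubes $U_a$, indexed by the nodes of a rooted tree. Each tube has coordinates $(x_a,z_a)$, a function $d_a$ and a generation $j(a)$. The root has generation $0$, and its coordinates are written $(x,z)$. The \emph{collar} $\{2\le|x_a|\le13.5\}$ of $U_a$ meets no other tube. The part inside the collar meets only the parent and the siblings of $a$, and the part outside meets only its children. Conditions on ``all $d_a$'' at a point refer to the tubes containing that point.

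\begin{lemma}\label{field}
There are absolute constants $c_0\le1\le C_0$ and a vector field $Y$ on $\{0.9<\min_ad_a<1.1\}$ such that $\|Y\|_{C^2}\le C_0$ and
$$\langle Y,\bar\nabla d_a\rangle\ge c_0\quad\text{whenever }d_a\le1.1 .$$
One has $Y=z$ in the part $\{|x|\le13.5\}$ of the root tube, and $Y=z_a$ in the part $\{|x_a|\ge3\}$ of each leaf.
\end{lemma}

\begin{proof}
We work in the coordinates of a parent. Put $V=d\,\bar\nabla d$ and, for each child, $V_a=d_a\bar\nabla d_a=(x-p_a,\ z-P_az)$. Since the disc is convex and contains $p_a$,
$$\langle V,V_a\rangle\ge d^2-|P_az|^2\ge0 .$$
Let $\widetilde V$ be obtained from $V$ by smoothing the function $(|x|-20)_+$ near $|x|=20$, with $|\widetilde V-V|\le10^{-3}$.

Let $\rho_a$ be a product of three fixed cutoff functions of $|P_az|^2/|z|^2$, $|z|$ and $d_a$. They are chosen so that $\rho_a=1$ when these quantities are respectively $\ge0.8$, $\ge0.5$ and $\le1.1$, and $\rho_a=0$ unless they are respectively $>0.6$, $>0.3$ and $<1.15$. By (S1), at most one $\rho_a$ is nonzero at each point. Set
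$$Y=\widetilde V+\tfrac1{100}\textstyle\sum_a\rho_aV_a .$$
Then $\langle Y,V\rangle\ge0.8$. Suppose $d_a\le1.1$. If $\rho_a=1$, then $\langle Y,V_a\rangle\ge0.0081-0.0011$. If $\rho_a<1$, then $d^2-|P_az|^2\ge0.16$, so $\langle Y,V_a\rangle\ge0.14$.

On $2\le|x_a|\le3$ we interpolate between $Y$ and $V_a$, and we continue in the same way in each child. The cutoffs involve only norms of projections, away from their zeros. So the $C^2$ bound is absolute.
\end{proof}

On a tree we prescribe the mean curvature
$$\cH=m-m^{3/2}\chi\,(d_a-1).$$
Here $\chi=0$ outside the leaves. In a leaf $U_a$, $\chi$ is a fixed cutoff function of $|x_a|$, equal to $0$ for $|x_a|\le14$ and to $1$ for $|x_a|\ge15$. This term holds the leaves in place, and it disappears in the limit.

A compact set $\Omega\subset\cU$ is \emph{confined} if $\Omega\subset\bigcup_a\{d_a\le1+\eta\}$ and the interior of $\Omega$ contains
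$$\{d_a\le1-2\eps\}\ \text{ and }\ \{|x_a|\le18,\ d_a\le1-\eta\}\ \text{ for every node},$$
$$\{d_a\le1-m^{-3}\}\ \text{ for every leaf}.$$
A \emph{solution} is a smooth, confined, stable domain with $h=\cH$ such that
\begin{equation}\label{upper}
\Omega\subset\bigcup_a\{d_a<1+\eta_{j(a)}\},\qquad \eta_j=(1-2^{-j-1})\eta .
\end{equation}

\section{A priori estimates for confined domains}\label{estimates}

In this section $\Omega$ is a confined domain, either smooth or given by Lemma \ref{min}, whose boundary $\Sigma$ has $h=\cH+g$. The function $g$ depends only on the coordinate $x$ of the root tube, is supported in $\{|x|\le9\}$, and satisfies $\|g\|_{C^1}\le\log^2m$. The operator $L$ is the one associated with $\cH+g$. We put $\psi=\langle\nu,Y\rangle$.

\begin{theorem}\label{apriori}
(1) If $\Omega$ is stable, then $\Sigma$ is smooth and $\psi\ge c_0/4$.

(2) If $\Sigma$ is smooth and $\psi\ge c_0/4$, then $-L\ge\frac\sigma2m^2\theta$, where $\sigma=c_0/(32C_0)$.
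\end{theorem}

The proof uses two weights. Fix a smooth radial function $w\ge\theta$, with $\|w\|_{C^2}=O(\theta)$, such that
$$w=\theta e^{b(9-|x|^2)}\ \text{ for }|x|\le3,\qquad w=100\,\theta_1e^{b(22^2-|x|^2)}\ \text{ for }13\le|x|\le22 .$$
In the leaves, modify $w$ on $|x|\ge20$ so that it is constant for $|x|\ge22$. Put
$$W_a=F_\theta\Big(\frac m2\big(1+w(x_a)-d_a\big)\Big),\qquad \widetilde W=\sum_aW_a,\qquad q_a=\partial_\nu\big(d_a-w(x_a)\big).$$
Where $|x_a|\le2$, the support of $W_a$ lies in $\{d_a\le1+\theta_1\}$. So, by (S3), there is $C_1$ such that $\widetilde W\le e^{C_1m\theta}$ at the points of $\Sigma$ where all $d_a\ge1$.

Choose a smooth nondecreasing function $J_0(r)$, with $\|J_0\|_{C^2}=O(\theta)$, equal to $0$ for $r\le2.5$ and to a constant $D$ for $r\ge13.5$. We require that
$$(w-J_0)'(r)\le-2br\theta\ \text{ on }[0,13.5],\qquad D\ge J_0(9)+(2C_1+1)\theta .$$
The formula $J=j(a)D+J_0(|x_a|)$ on $U_a$ defines a function on $\cU$ that is locally constant outside the collars. The second weight is $W=e^{-mJ/2}\,\widetilde W$.

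\begin{lemma}\label{weights}
On $\Sigma$ one has $1\le\widetilde W\le e^{2\eps m}$, and
\begin{align}
\Delta\widetilde W&\le Cm^2\theta\,\widetilde W-\frac{m^2}8\sum_a(1-q_a)^2W_a,\label{w1}\\
\Delta W&\le(-m^2\theta+Cm^2\theta\chi)\,W.\label{w2}
\end{align}
\end{lemma}

\begin{proof}
The bounds on $\widetilde W$ follow from confinement and (S1).

Consider a point of $\Sigma$ where a parent meets its children, or where children meet each other. The number of children with $W_a\neq0$ is at most $N$, and $N\le m^2\widetilde W$. Indeed, this follows from (S2) if $d\ge1+4\theta_1$. Otherwise the term of the parent is at least $e^{48m\theta_1}$, and (S3) applies. Now sum \eqref{t2} over the nonzero terms. The total error is at most $Cm^4e^{-m\theta/2}\,\widetilde W$, which is negligible. Since $h=m$ and $J$ is locally constant there, both inequalities follow.

At every other point a single tube is involved, and $d_a\le1+\eta$. We apply \eqref{t1} with $w$ to get \eqref{w1}, and with $w-J_0$ to get \eqref{w2}. For the latter, note that $\bar\Delta(w-J_0)\le-7m\theta$, except in the part $\{|x_a|\ge20\}$ of a leaf, where $\chi=1$.

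It remains to estimate the last term of \eqref{restr}. Divided by the weight, it equals $\frac m2(h-m)q$, with $q$ as in \eqref{t1}. On the support of $g$ this is $O(m\log^2m)$. Where $\chi>0$, confinement gives $-m^{3/2}\eta\le h-m\le m^{-3/2}$. The term is then $O(1)$ if $q\ge0$, and at most $\frac{m^2}8(1-q)^2$ if $q<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
From $\Delta\nu=\nabla h-|A|^2\nu$ and Lemma \ref{field} we get
$$\big|L\psi-\langle Y,\bar\nabla(\cH+g)\rangle\big|\le C_2(\sqrt m|A|+m),$$
with $C_2$ absolute. Let $\kappa$ be a function with values in $[0,1/2]$. Where $\chi>0$ we have $Y=z_a$, so $\langle Y-\kappa\nu,\bar\nabla d_a\rangle\ge1/4$. Also $m^{3/2}\eta=o(m)$. Therefore
\begin{equation}\label{angle}
L(\psi-\kappa)\le-\Delta\kappa-\kappa|A|^2-\tfrac14m^{3/2}\chi+2C_2(\sqrt m|A|+m).
\end{equation}

(1) Let $\Phi=-\frac2m\log\widetilde W$, so that $-4\eps\le\Phi\le0$. Suppose $\psi\le c_0/2$ at some point. By Lemma \ref{field}, $|\nu-\bar\nabla d_a|\ge c_0/(2C_0)$ there, for every $a$ with $W_a\ne0$. Then \eqref{w1} gives $\Delta\Phi\ge c_1m$ at that point, with $c_1>0$ absolute.

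Take $\kappa=c_0/2+\Lambda\Phi$, where $\Lambda$ is a large absolute constant. We now fix $\eps\le\min\{10^{-2},c_0/(16\Lambda)\}$, so that $c_0/4\le\kappa\le c_0/2$. Put $f=\kappa-\psi$. On $\{f>0\}$, \eqref{angle} gives
$$Lf\ge\Lambda c_1m+\frac{c_0}4|A|^2-2C_2(\sqrt m|A|+m)\ge1 .$$
For $\zeta$ compactly supported in the regular part of $\Sigma$, stability applied to $\zeta f_+$ yields
$$\int\zeta^2f_+\le\int\zeta^2f_+Lf\le\int f_+^2|\nabla\zeta|^2 .$$
The function $f$ is bounded and the singular set has zero capacity. Hence $f\le0$, and $\psi\ge c_0/4$. It follows that $\Omega$ is locally the subgraph of a Lipschitz function, which is smooth by elliptic regularity \cite{GT}.

(2) Let $\psi_0=\psi-c_0/8$, so that $c_0/8\le\psi_0\le C_0$. By \eqref{angle},
$$L\psi_0/\psi_0\le-2\sigma(|A|^2+m^{3/2}\chi)+Cm .$$
Moreover $\partial_\nu(\cH+g)\le m^{3/2}\chi+o(m)$. By concavity of the geometric mean, for every positive function $Z$,
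\begin{equation}\label{mean}
\frac{L(\psi_0^{1-\sigma}Z^\sigma)}{\psi_0^{1-\sigma}Z^\sigma}\le\sigma\frac{\Delta Z}Z-\frac\sigma2m^{3/2}\chi+C_3m ,
\end{equation}
with $C_3$ absolute. Since $m\ll m^2\theta\ll m^{3/2}$, inequality \eqref{w2} shows that
\begin{equation}\label{phi}
\phi=\psi_0^{1-\sigma}W^\sigma\quad\text{satisfies}\quad L\phi\le-\frac\sigma2m^2\theta\,\phi .
\end{equation}
\end{proof}

\begin{remark}\label{graph}
By Theorem \ref{apriori}, a stable $\Sigma$ is a Lipschitz graph in a ball of fixed radius about each of its points. So all derivatives of $A$ are bounded independently of the tree. In the part $\{|x|\le13\}$ of the root tube, $\Sigma=\{|z|=u(x,z/|z|)\}$. The \emph{radial function} $u$ satisfies $|u-1|\le\eta$ and has an absolute Lipschitz constant.
\end{remark}

We now estimate how a solution responds to a force applied near its center. The essential point is that the response is much smaller than $\eta$.

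\begin{proposition}\label{response}
Let $\Omega$ be a solution with radial function $u$. Let $R\in\{4,8\}$ and $1\le\Gamma\le\log^{3/2}m$. Let $g$ be $\Gamma$ times a fixed cutoff function, equal to $1$ for $|x|\le R$ and to $0$ for $|x|\ge R+1$. Then there is a smooth, strictly stable domain $\Omega'\supset\Omega$ with $h=\cH+g$, contained in $\bigcup_a\{d_a<1+\eta_{j(a)+1}\}$. Its radial function $u'$ is Lipschitz with an absolute constant, and
$$u'-u\le\frac{C\Gamma}m\ \ (|x|\le11),\qquad u'-u\ge\frac{\Gamma}{Cm}\ \ (|x|\le R-1),$$
$$u'-u<m^{-2}\ \ (R+2\le|x|\le13).$$
\end{proposition}

\begin{proof}
We solve $h=\cH+\tau g$ for $0\le\tau\le1$ by the continuity method, among confined stable domains. Such domains are strictly stable by Theorem \ref{apriori}, so the implicit function theorem continues the family. By Remark \ref{graph}, the family can be continued to the end of any interval on which it is confined.

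The normal speed $f$ satisfies $Lf=-g$. Hence $f\ge0$, and the lower inclusions in the definition of confinement persist. By \eqref{phi} and the maximum principle,
$$f\le\phi\,\big/\min_{{\rm supp}\,g}\phi .$$
The choice of $J_0$ then gives two estimates. First, in the root tube,
\begin{equation}\label{d1}
f\le Ce^{-\sigma m\theta/2}\quad\text{for }R+2\le|x|\le13.5 .
\end{equation}
Second, consider a point of a tube of generation $j$, outside the part $\{|x|\le13.5\}$ of the root tube, at which all $d_a\ge1$. There $J\ge\max(j,1)D$ and $\widetilde W\le e^{C_1m\theta}$, while $W\ge e^{-mJ_0(9)/2}$ on the support of $g$. So at such a point
\begin{equation}\label{d2}
f\le Ce^{-\sigma m\theta\max(j,1)/2}.
\end{equation}

On $\{|x|\le11\}$ we use the function $Z=\exp(-\alpha|z|-\beta|x|^2)$, where $\alpha=500K\beta$ and $\beta$ is a constant. With $q=\langle\nu,z/|z|\rangle$ we have $|\langle x,\nu\rangle|\le11\sqrt{2(1-q)}$, so
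$$\frac{\Delta Z}Z\le-\alpha m(1-q)+22\beta m\sqrt{2(1-q)}-2\beta k+o(m)\le-\beta k .$$
Choose $\beta$ so that $\sigma\beta k\ge(C_3+1)m$. By \eqref{mean}, the function $\phi_1=\psi_0^{1-\sigma}Z^\sigma$ satisfies $L\phi_1\le-m\phi_1$, and $C^{-1}\le\phi_1\le C$. The maximum principle, with \eqref{d1} on $\{|x|=11\}$, gives $f\le C\Gamma/m$ for $|x|\le11$.

Next let $\zeta(x)$ be a cutoff function, equal to $1$ for $|x|\le R-1$ and supported in $\{|x|\le R\}$. Then $L\zeta\ge-Cm$, so $f\ge\Gamma\zeta/(Cm)$. The radial speed lies between $f$ and $Cf$. Integrating in $\tau$ gives the three estimates on $u'-u$.

Finally, follow a point of the boundary along its normal trajectory and consider
$$\min_a\big(d_a-1-\eta_{j(a)}-\tau2^{-j(a)-2}\eta\big).$$
This is negative at $\tau=0$, by \eqref{upper}. If it vanishes, then all $d_a\ge1$. The estimates above then give $f<2^{-j(a)-2}\eta$ for every tube containing the point. So the minimum cannot reach $0$ from below. Since $\eta_j+2^{-j-2}\eta=\eta_{j+1}<\eta$, the family remains confined and $\Omega'$ satisfies the stated inclusion.
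\end{proof}

\section{A random choice of the placements}\label{random}

For a function $u$ on $\{|x|\le3\}\times\mathbb S^m$ and a placement $a$, put
$$T_a(u)=\{|x_a|\le3,\ |z_a|<u(x_a,z_a/|z_a|)\}.$$
We choose the placements so that these sets cover the cylinder of radius slightly less than $1$, and have small multiplicity outside the cylinder of radius slightly more than $1$. The accuracy $\gamma$ is much better than the accuracy $\eta$ with which $u$ is known.

\begin{proposition}\label{place}
Let $u$ be $C$-Lipschitz with $|u-1|\le\eta$, and let $\gamma_0\le\gamma\le C\gamma_0$. There is an admissible set $S$ with the following properties.
\begin{itemize}
\item[(a)] Each point with $d\ge1+4\gamma$ lies in at most $m^2$ of the sets $T_a(u+\gamma)$.
\item[(b)] Each point with $|x|=18$ and $|z|\le1-8\gamma$ lies in some $T_a(u)$.
\item[(c)] Each point with $|x|\ge18$ and $d\le1-2\eps$ has $d_a<1-\eta$ for some $a$.
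\end{itemize}
\end{proposition}

The matrices $Q$ allowed in a placement carry a probability measure $dQ$ that is invariant under rotation of the $z$-variable on both sides. Fix $X$ with $|z|=r\le2$, and let $p$ range over all of $\R^k$. By \eqref{da}, the $dp\,dQ$-measure of $\{a: X\in T_a(u)\}$ is
$$\mu_u(r)=|B^k|\ \mathbb E\,\big(u(\xi,\omega)^2+|\xi|^2-r^2\big)_+^{k/2}.$$
Here $B^k$ is the unit ball of $\R^k$, $\xi$ is the projection to $\R^k$ of a uniform point on the sphere of radius $r$ in $\R^{m+1}$, and $\omega$ is uniform on $\mathbb S^m$ and independent of $\xi$. For a constant $s$, the function $\mu_s(r)=r^k\mu_{s/r}(1)$ is nonincreasing in $r$.

\begin{lemma}\label{slope}
Let $u,u',r$ and $r+t$ be within $4\theta_1$ of $1$, with $t\ge0$ and $u'\le u+t/2$. Then
\begin{equation}\label{m1}
\tfrac12|B^k|(k/2m)^{k/2}\le\mu_u(r)\le2|B^k|(11k/m)^{k/2},
\end{equation}
\begin{equation}\label{m2}
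\mu_{u'}(r+t)\le2e^{-mt/30}\mu_u(r).
\end{equation}
\end{lemma}

\begin{proof}
The variable $y=|\xi|^2/r^2$ has density proportional to $y^{k/2-1}(1-y)^{(m-k-1)/2}$, and concentrates at $k/m$. This gives the lower bound in \eqref{m1}.

For $y\ge k/m$, the integrand of $\mu_u(r)$ is proportional to $y^k(1-y)^{(m-k-1)/2}$, up to a factor $e^{o(k)}$. For $y\ge9.9k/m$, this expression is less than $5^{-k}$ times its value at $2k/m$. So the region $|\xi|^2\le10k/m$ contributes a fraction $1-o(1)$ of $\mu_u(r)$. This gives the upper bound.

In that region, use $(\xi,\omega)$ as variables of integration. The density of $\xi$ is proportional to $r^{1-m}(r^2-|\xi|^2)^{(m-k-1)/2}$, and its logarithmic derivative in $r$ is at most $20k$. The quantity $u^2+|\xi|^2-r^2$ is at most $11k/m$. It decreases by at least $0.9\,t$ when $(u,r)$ is replaced by $(u',r+t)$. So the integrand is multiplied by at most $e^{20kt-mt/25}$, which is at most $e^{-mt/30}$ for large $K$.
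\end{proof}

\begin{proof}[Proof of Proposition \ref{place}]
Let $S$ be a Poisson process on the placements, with intensity
$$\lambda\,dp\,dQ,\qquad \lambda=1/\mu_u(1).$$
By \eqref{m1}, the mean of $\#S$ is at most $2(800K)^{k/2}$. Taking nets in the unit spheres of two independent random $k$-planes shows that $\|P_aP_{a'}\|>1/10$ has probability at most $2\cdot81^ke^{-m/800}$. So (S1) holds with probability $1-o(1)$ when $K$ is large.

Given (S1), only points with $|x|\le22$ and $|z|\le2$ matter. Take an $m^{-3}$-net of this region; it has $e^{O(m\log m)}$ points. For a Poisson variable, each of the following statements fails with probability at most $e^{-m^2}$:
\begin{itemize}
\item if the mean is at most $1$, the variable is at most $m^2$;
\item if the mean is at least $m^2$, the variable is positive;
\item if the mean is at most $M$, where $M\ge m^2$, the variable is at most $8M$.
\end{itemize}
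It therefore suffices to estimate means at the points of the net, with a tolerance $m^{-2}$ in the radii.

\emph{Properties (S2) and (a).} Suppose first that $|x|\le20$, so that $d=|z|$. If $|z|\ge1+3\theta_1$, then \eqref{m2} and monotonicity give $\lambda\mu_{1+\theta_1+m^{-2}}(|z|)\le1$. If $1+3\gamma\le|z|\le1+3\theta_1$, then \eqref{m2} gives $\lambda\mu_{u+3\gamma/2}(|z|)\le1$.

Suppose next that $|x|>20$ and $d\ge1$. Since $|p_a|\le20-\eps$, \eqref{da} gives $d_a^2\ge d^2+\eps^2-|P_az|^2$. So $d_a\le1+2\theta_1$ forces $|P_az|^2\ge\eps^2|z|^2/8$. For large $K$, this has probability at most $e^{-c_2\eps^2m}$, with $c_2$ absolute. Multiplying by the mean of $\#S$, we again get a mean at most $1$.

\emph{Property (b).} Near $|x|=18$, the constraint on $|p_a|$ plays no role. So the mean number of sets $T_a(u-\gamma)$ containing $X$ is $\lambda\mu_{u-\gamma}(|z|)$. For $1-\theta\le|z|\le1-7\gamma$, it is at least $\frac12e^{7m\gamma/30}\ge m^2$, by \eqref{m2}. For $|z|\le1-\theta$, it is at least $\lambda\mu_{1-2\eta}(1-\theta)\ge m^2$.

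\emph{Property (c).} Let $x'$ be the point of the disc nearest to $X$. The annulus of admissible centers contains a ball of radius $\eps/4$ that lies within distance $3\eps/2$ of $x'$. By \eqref{m1}, the mean number of $p_a$ in this ball is at least $m^2$. For each of them, $d_a\le|X-p_a|\le1-\eps/2$.

\emph{Property (S3).} For a closed convex set $\mathcal C\subset\R^k$, let $M_{\mathcal C}(s)$ be $\lambda$ times the measure of $\{p\in\mathcal C,\ d_a(X)\le s\}$. We claim that, for $s\le1$ and $0\le t\le2\theta_1$,
\begin{equation}\label{m3}
M_{\mathcal C}(s+t)\le e^{13mt}M_{\mathcal C}(s)+1 .
\end{equation}
Let $x'$ be the point of $\mathcal C$ nearest to $x$. By \eqref{m1}, the centers with $|p-x'|^2\le k/4m$ contribute at most $1$. To the other centers, apply the homothety with center $x'$ and ratio $1-12tm/k$. It maps $\mathcal C$ into itself and lowers $|x-p|^2$ by at least $3t$. Its Jacobian is at least $e^{-13mt}$. This proves \eqref{m3}.

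If $|x|\ge17$, only centers with $|p|>15$ matter, and we take $\mathcal C=\{|p|\le20-\eps\}$. Either $M_{\mathcal C}(1-2\eta)\ge m^2$, and then some $d_a(X)\le1-2\eta$. Or \eqref{m3} bounds the mean of $N$ by $m^2e^{26m\theta_1}+1$.

If $|x|\le17$, we may assume $|z|\ge1-2\eta$, and we take $\mathcal C=\R^k$. Then $M_{\mathcal C}((1-2\eta)^2)\le\lambda\mu_{1-2\eta}(1)\le1$, and \eqref{m3} gives the same bound.

Thus all the required properties hold together with probability $1-o(1)$.
\end{proof}

\section{Solutions on trees of arbitrary depth}\label{gluing}

\begin{theorem}\label{induction}
For every $\ell\ge0$, there is a tree of depth $\ell$ that carries a solution.
\end{theorem}

\begin{proof}
For $\ell=0$, take the cylinder $\{|z|\le1\}$ in a leaf. It is stable by Theorem \ref{apriori}(2).

Let $\Omega$ be a solution of depth $\ell$, with radial function $u$. We apply Proposition \ref{response} twice.

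First take $R=8$ and $\Gamma$ a large constant times $\log m$, and call the result $\Omega'$. Since $u'$ is Lipschitz, the constant can be chosen so that
\begin{equation}\label{sep}
\{|x|\le7,\ |z|\le u+m^{-2}\}\ \text{ has distance at least }2\gamma_0\text{ from the complement of }\Omega'.
\end{equation}
There is $\gamma$, with $\gamma_0\le\gamma\le C\gamma_0$, such that $u'<u+\gamma$ for $|x|\le11$.

Then take $R=4$ and $\Gamma$ a larger constant times $\log m$, and call the result $\Omega''$. We can arrange that
\begin{equation}\label{cross}
u''>u'\ \text{ for }|x|\le3,\qquad u''<u+m^{-2}\ \text{ for }6\le|x|\le7 .
\end{equation}

Let $S$ be given by Proposition \ref{place} for $u$ and $\gamma$, and let $\cU$ be the corresponding tree of depth $\ell+1$. Denote by $\Omega_a,\Omega_a',\Omega_a''$ the copies of our three domains in $\cU_a$. Move $\Omega_a$ slightly inwards, so that it has $h<\cH$. Move $\Omega_a''$ slightly outwards, so that it has $h>\cH$. If these motions are small enough, they preserve \eqref{cross}, the inclusions satisfied by the two domains, and the covering in Proposition \ref{place}(b). Put
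$$w^+=9\gamma\,e^{b(22^2-|x|^2)} .$$
For $|x|\le22$ we have $9\gamma\le w^+=O(\gamma_0)=o(\eta)$.

\emph{The lower barrier.} Let
$$E^-=\{|x|\le18,\ |z|\le1-w^+\}\cup\bigcup_{a\in S}\Omega_a .$$
The lateral boundary of the first set has
$$h\le m+2mw^++(1+o(1))\bar\Delta w^+<m .$$
Its face $\{|x|=18\}$ lies in the interior of $\bigcup_a\Omega_a$, by Proposition \ref{place}(b). So $E^-$ is a lower barrier in the sense of Lemma \ref{min}.

\emph{The upper barrier.} Let $\delta_a$ be the distance to the complement of $\Omega_a'$. Let $\mathcal V$ be the union of the new root tube $U$ and the parts $\{|x_a|<7\}$ of the tubes of its children. On $\mathcal V$ we have $\cH=m$, and we define
$$Z=F_\gamma\Big(\frac m2(1+w^+-d)\Big)+\sum_{a\in S}F_{\gamma_0}\Big(\frac m2(\delta_a-\gamma_0)-2\Big).$$
Where $Z<2$, we have $d\ge1+4\gamma$ and $\delta_a\le2\gamma_0$ for all $a$. By Proposition \ref{place}(a), at most $m^2$ of the $\delta_a$ are then positive. The points of $\partial\Omega_a'$ that realize them have $|x_a|\le8$, so they have $h\ge m+1$. Lemmas \ref{tube} and \ref{depth} give, for every constant unit vector $v$,
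$$\cD_vZ\le-\frac m2Z+Cm^{-2}\le-1\qquad\text{on }\{1/2<Z<2\}.$$
These inequalities are linear with constant coefficients, so they survive mollification. Let $\widehat Z$ be a fine mollification of $Z$. Let $E_1=\{\widehat Z\ge t\}$, where $t\in(3/4,4/5)$ is a regular value. For the outer normal $\nu$ of $E_1$,
$$0>\cD_\nu\widehat Z=(m-h)|\bar\nabla\widehat Z| .$$
So $\partial E_1$ has $h>m$. Moreover $\{Z\ge1\}\subset{\rm int}\,E_1$ and $E_1\subset\{Z>0\}$.

By \eqref{sep} and \eqref{cross}, we have $E_1\subset\Omega_a''$ where $2<|x_a|<3$, and $\Omega_a''\subset E_1$ where $6<|x_a|<7$. Define $E^+$ to be
\begin{itemize}
\item $E_1$ in $U$ and in the parts $\{|x_a|\le2.5\}$ of the tubes of the children;
\item $E_1\cap\Omega_a''$ in the parts $\{2.5\le|x_a|\le6.5\}$;
\item $\Omega_a''$ in the rest of $\cU_a$.
\end{itemize}
Then $E^+$ is an upper barrier. By \eqref{sep}, $Z\ge1$ on $E^-\cap\mathcal V$. Also $\Omega_a\subset{\rm int}\,\Omega_a''$. Hence $E^-\subset{\rm int}\,E^+$.

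\emph{The new solution.} Let $\widehat\Omega$ be the minimizer given by Lemma \ref{min}. Its interior contains $E^-$. This gives the lower inclusions in the definition of confinement. For the old nodes they are inherited. For the new root they follow from $w^+<\eta$ and Proposition \ref{place}(c).

On the other hand,
$$\widehat\Omega\subset E^+\subset\{d<1+\eta_0\}\cup\bigcup_{a\in S}(\Omega_a'\cup\Omega_a'').$$
The generation of each old node has increased by one. So the inclusion in Proposition \ref{response} gives \eqref{upper} for $\widehat\Omega$. Thus $\widehat\Omega$ is confined and stable, and it is smooth by Theorem \ref{apriori}(1). It is a solution of depth $\ell+1$.
\end{proof}

\section{Applications to do Carmo's question}\label{applications}

\begin{theorem}\label{main}
There is $n_0$ with the following property. Let $n\ge n_0$, and let $\mathcal N$ be the simply connected space form of dimension $n+1$ and curvature $c\in\{0,1,-1\}$. Let $H>0$ if $c=0$, and $H\ge H_0(n)$ if $c\neq0$. Then there is a complete, connected, noncompact hypersurface $M$ immersed in $\mathcal N$, with constant mean curvature $H$ and bounded second fundamental form, such that for some $\mu>0$
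\begin{equation}\label{strict}
\int_M|\nabla f|^2\ge\int_M(|A|^2+nc+\mu)f^2\qquad\text{for all }f\in C_0^\infty(M).
\end{equation}
\end{theorem}

\begin{proof}
Suppose first that $c=0$. By scaling, we may assume $nH=m$. Let $\Sigma_\ell$ be the boundary of a solution of depth $\ell$, and choose $X_\ell\in\Sigma_\ell$ in the root tube, with $x=0$. A curve from $X_\ell$ to the part $\{|x_a|\ge14\}$ of a leaf crosses $\ell+1$ collars. So it has length at least $10\ell$. Outside these parts $\cH=m$, and the placements compose to a local isometry into $\R^{n+1}$.

Thus the intrinsic ball of radius $10\ell$ about $X_\ell$ is immersed in $\R^{n+1}$ with $h=m$. It satisfies \eqref{strict} with $\mu=\frac\sigma2m^2\theta$, by Theorem \ref{apriori}. By Remark \ref{graph}, all derivatives of its second fundamental form are bounded independently of $\ell$. A subsequence converges, smoothly and in the pointed sense, to a complete connected immersed hypersurface $M$. The mean curvature, the curvature bound and \eqref{strict} pass to the limit. If $M$ were compact, $f=1$ would violate \eqref{strict}.

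Now let $c\ne0$. Fix $n\ge n_0$ and rescale so that $nH=m$. The ambient curvature $\bar c$ is then as small as we wish when $H$ is large. We repeat the construction with the following changes. In this paragraph and the next two, $O(\bar c)$ may depend on $n$.

Each tube carries the metric of the space form, written in normal coordinates at its center. Each placement is replaced by the rotation $Q_a$ followed by the transvection from the origin to $p_a$. The metrics and the placements change by $O(\bar c)$ in $C^4$, and the copies $\Omega_a$ are still exact isometric copies. In a leaf, we interpolate to the flat metric on $22\le|x|\le23$. The implicit function theorem perturbs the cylinder to a solution of depth $0$.

The operator $L$ gains a Ricci term $O(\bar c)$. The inequalities of Lemmas \ref{tube} and \ref{field} gain errors $O(\bar c)$, and \eqref{angle} gains $O(\bar c)(1+|A|)$. In Lemma \ref{depth} the eigenvalues become
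$$(1+\bar ct^2)\frac{\kappa_i}{1-\kappa_it}+\bar ct,\qquad t=\frac{\tan(\sqrt{\bar c}\,\delta)}{\sqrt{\bar c}},$$
so the same proof gives the lemma with $m/4$ in place of $m/2$. Mollification is replaced by averaging over the isometries close to the identity, which preserves the family of inequalities $\cD_vZ\le-1$. The conclusions of Proposition \ref{place} were proved with a tolerance in the radii, so they persist.

Each of these errors involves only one parent and its children, and so it is independent of the depth. For small $|\bar c|$ the errors are absorbed in the estimates, and Theorem \ref{induction} holds. We pass to the limit as before. The limit is noncompact because $|A|^2+n\bar c>0$.
\end{proof}

\begin{corollary}
There is an integer $n_*\ge7$ such that $\R^{n+1}$, $n\geq 2$, contains a complete, noncompact, stable immersed hypersurface with constant mean curvature $H\ne0$ if and only if $n\ge n_*$.
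\end{corollary}

\begin{proof}
The product of such a hypersurface with a line is another one. So the set of dimensions in which one exists is a half-line. It is nonempty by Theorem \ref{main}, and it contains no $n\le6$ by \cite[Theorem 1.2]{W}.
\end{proof}

\begin{remark}
For $n\ge n_0$, the conclusion of \cite[Corollary 6.3]{INS} fails without a growth condition in all three space forms, even under a curvature bound. Likewise, the volume growth hypothesis of \cite{INS2,NP} and the proper embeddedness in \cite{N} cannot be dropped. The compactness theorems of \cite{W} in $\mathbb S^{n+1}$ and $\mathbb H^{n+1}$ do not extend to these dimensions, whatever lower bound is imposed on $H$.
\end{remark}

\begin{remark}
We have not determined $n_*$. The value of $n_0$ given by the proof is very large, and we have not estimated it. The question remains open for $7\le n<n_0$.
\end{remark}

\end{document}
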